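# Surface groups in hyperbolic 4-space without Cannon–Thurston maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge158$ we construct a discrete, faithful, purely loxodromic representation of the closed surface group of genus $g$ in $\mathrm{Isom}^+(\mathbb H^4)$ with no Cannon–Thurston map. Its limit set is connected but not locally connected. We also obtain representations with no Cannon–Thurston map for free groups of every rank at least 44. Dimension four is the least possible.

## 1. Introduction

Let $\rho:\Gamma\to\mathrm{Isom}(\mathbb H^n)$ be a representation of a word-hyperbolic group. A *Cannon–Thurston map* for $\rho$ is a continuous extension of an orbit map to $\Gamma\cup\partial\Gamma$ that sends $\partial\Gamma$ into $\partial\mathbb H^n$.

**Previous results.** For discrete, faithful, purely loxodromic representations of closed surface groups and finitely generated free groups with $n\le3$, such a map always exists. This is a theorem of Mj [9, 10], completing work begun by Cannon and Thurston [3]. Mj [9] also proved that connected limit sets of finitely generated discrete groups in dimension three are locally connected. He asked whether Cannon–Thurston maps exist for surface groups in higher dimensions [11, Question 6.13].

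Dular [6] answered this negatively, adapting a construction of Baker and Riley [1]. He obtained counterexamples for every genus $g\ge431$ and for the free group of rank 287, acting on hyperbolic spaces of unspecified dimension. The preprint [13], whose full text I have not seen, also gives a free counterexample inside a convex cocompact group. To my knowledge, no counterexample was known in $\mathbb H^4$.

**Theorem A.** *For every $g\ge158$, the closed orientable surface group $\Gamma$ of genus $g$ has a discrete faithful representation $\rho:\Gamma\to\mathrm{Isom}^+(\mathbb H^4)$ with the following properties.*

1. *All nontrivial elements are loxodromic, with translation lengths bounded away from zero.*
2. *There is no Cannon–Thurston map. More precisely, there are $b,d,h_n\in\Gamma$ with*
$$h_nd^+\to b^+\ \text{ in }\partial\Gamma,\qquad \rho(h_n)\rho(d)^+\to\rho(b)^-\ \text{ in }\partial\mathbb H^4,$$
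*where $\pm$ denote attracting and repelling fixed points.*
3. *The limit set is connected but not locally connected. In particular, it is not the image of any continuous map from the circle.*

*For every $r\ge44$, the free group of rank $r$ has a discrete faithful representation in $\mathrm{Isom}^+(\mathbb H^4)$ satisfying (1) and (2).*

Together with Mj's theorems and the inclusions $\mathbb H^4\subset\mathbb H^n$, this settles the question in every real hyperbolic space.

**Corollary B.** *Cannon–Thurston maps exist for all discrete, faithful, purely loxodromic representations of closed hyperbolic surface groups in $\mathrm{Isom}(\mathbb H^n)$ if and only if $n\le3$. The same holds for finitely generated free groups.*

Compared with [6], Theorem A gives the optimal dimension, smaller genus and rank, and the stronger failure (3). Dular's examples lie in convex cocompact groups, and I do not claim this for the examples here. I also do not claim that 158 and 44 are optimal.

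**Method.** We first find a uniformly loxodromic free group $H$ of rank 43 that is normalized by a translation of $\mathbb R^3$. It is a fibre subgroup in a right-angled reflection group whose nerve is a torus with two holes. The fibration uses the colouring method of Jankiewicz, Norin and Wise [8]. Related reflection groups, with closed surfaces as nerves, appear in [5].

The limit set of $H$ lies in a tube around a line. A homothety $b$ moves this tube off itself, so $F=H*\langle b\rangle$ is discrete, although $b^-=\infty$ is a limit point of $H$. This gives the obstruction underlying [1, 6].

Finally, we enlarge $F$ to a closed surface group by reflecting in chains of balls. This combines Davis's reflection trick [4] with necklaces in the spirit of [7].

## 2. Conventions and tools

A *ball* is a closed round ball $B\subset S^3=\partial\mathbb H^4$. It spans a closed half-space $\hat B\subset\mathbb H^4\cup S^3$, whose bounding hyperplane is its *wall*. Balls are *tangent* if they meet in exactly one point, and *orthogonal* if their boundary spheres meet at right angles.

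For a discrete group, $\Lambda$ denotes the limit set and $\Omega=S^3\setminus\Lambda$. The action on $\mathbb H^4\cup\Omega$ is properly discontinuous. If the group is non-elementary, every orbit in $\Lambda$ is dense in $\Lambda$.

A group is *uniformly loxodromic* if there is $\varepsilon>0$ with $\operatorname{dist}(x,gx)\ge\varepsilon$ for all $x\in\mathbb H^4$ and all $g\ne1$. Such a group is discrete and torsion-free, and satisfies Theorem A(1).

We use two standard results.

**Reflection groups** [12, Chapter 5]. Let $\{B_v\}$ be balls, any two of which are orthogonal or have disjoint interiors. Suppose their walls are locally finite and the polyhedron $P\subset\mathbb H^4$ outside the open half-spaces has nonempty interior. Then the reflections $v$ generate a discrete right-angled Coxeter group, in which the commuting pairs of generators are the orthogonal pairs. This group acts simply transitively on the chambers $wP$, and $P$ is a strict fundamental domain. If a reduced word for $w$ begins with $v$, then $w\bar P\subset\hat B_v$, where $\bar P$ is the closure in $\mathbb H^4\cup S^3$. The *folding map* $\mathbb H^4\to P$, which sends each point to its orbit representative, is 1-Lipschitz.

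**Morse lemma** [2, Lemma 2.5 and Corollary 2.6]. Let $\phi$ be a function on a cube complex that is affine on cubes, nonconstant on edges and integer-valued on vertices. If all ascending and descending links are contractible, the inclusion of each level set is a homotopy equivalence.

**Lemma 2.1.** *In a reflection group as above, let $x\in P$ and $\operatorname{dist}(x,wP)<\varepsilon$. Then $w$ is a product of generators whose walls are at distance less than $\varepsilon$ from $x$.*

*Proof.* Join the interiors of $P$ and $wP$ by a generic path in the open $\varepsilon$-ball about $x$. The types of the faces it crosses spell $w$. Each crossing point folds to a point of the corresponding wall at distance less than $\varepsilon$ from $x$. ∎

## 3. A reflection group

Give $\mathbb C^2\times\mathbb R$ the Lorentz form $\langle(x,t),(x',t')\rangle=x\cdot x'-tt'$, where the dot is the real inner product. Regard $S^3$ as the unit sphere of $\mathbb C^2$. A unit spacelike vector $(a,\beta)$ defines the ball $\{x\in S^3:x\cdot a\ge\beta\}$.

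Put $\zeta=e^{i\pi/6}$, $\omega=e^{i\pi/4}$ and
$$I=\{(k,j)\in\mathbb Z/12\times\mathbb Z/8:\ k\equiv j \bmod 2\}.$$
For $v=(k,j)\in I$, let $B_v$ be the ball defined by
$$\nu_v=\begin{cases}(\sqrt2\,\zeta^k,\ \sqrt2\,\omega^j,\ \sqrt3)& j\text{ even},\\ (\sqrt2\,\zeta^k,\ \sqrt3\,\omega^j,\ 2)& j\text{ odd}.\end{cases}$$
Call $B_v$ *even* or *odd* accordingly. Direct computation gives
$$\langle\nu_{(k,j)},\nu_{(k',j')}\rangle=2\cos\frac{\pi(k-k')}6-\mu,\tag{3.1}$$
with $\mu$ as follows.

| $j-j'$ | $0$ | $\pm1$ | $\pm2$ | $\pm3$ | $4$ |
|---|---|---|---|---|---|
| $\mu$, $j$ even | $1$ | $\sqrt3$ | $3$ | $3\sqrt3$ | $5$ |
| $\mu$, $j$ odd | $1$ | $\sqrt3$ | $4$ | $3\sqrt3$ | $7$ |

The vectors are therefore unit vectors, and each ball is smaller than a hemisphere. For $v\ne v'$ there are three cases.

- If $v-v'\in\{\pm(2,0),\pm(1,1),\pm(1,-1)\}$, the product is $0$ and the balls are orthogonal. Call $v,v'$ *adjacent*.
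- If $v-v'=\pm(0,2)$ and the balls are even, the product is $-1$ and the balls are tangent. Call $v,v'$ *tangent*.
- Otherwise the product is less than $-1$ and the balls are disjoint.

The flag complex $\hat L$ of the adjacency graph is a quotient of the triangular lattice. It is a torus with 48 vertices, 144 edges and 96 triangles.

Give $v=(k,j)$ the *colour* $c(v)=k\bmod3$ and the *sign* $\epsilon(v)=(-1)^{(k+j)/2}$. Adjacent vertices have different colours. Tangent vertices have equal colours and opposite signs.

Delete the two adjacent pairs
$$\{(1,-1),(2,-2)\},\qquad\{(7,3),(8,2)\}.$$
Each pair has colours 1 and 2. The first has sign $+$ and the second has sign $-$. Let $V$ be the set of remaining vertices and $L$ the full subcomplex on $V$. The first hole is bounded by the following octagon, in cyclic order.

| | $q_1$ | $p_1$ | $q_2$ | $p_2$ | $q_3$ | $p_3$ | $q_4$ | $p_4$ |
|---|---|---|---|---|---|---|---|---|
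| $(k,j)$ | $(-1,-1)$ | $(0,0)$ | $(2,0)$ | $(3,-1)$ | $(4,-2)$ | $(3,-3)$ | $(1,-3)$ | $(0,-2)$ |
| colour | 2 | 0 | 2 | 0 | 1 | 0 | 1 | 0 |
| sign | $-$ | $+$ | $-$ | $-$ | $-$ | $+$ | $-$ | $-$ |

The second is bounded by $q_i'=q_i+(6,4)$ and $p_i'=p_i+(6,4)$, which have the same colours and the opposite signs. The octagons are disjoint. Thus $L$ is a compact orientable surface with two boundary circles, 44 vertices, 122 edges and 76 triangles.

A *state* is a triple $\sigma=(\sigma_0,\sigma_1,\sigma_2)\in\{\pm1\}^3$. Let $L_\sigma\subset L$ and $\hat L_\sigma\subset\hat L$ be the full subcomplexes on the vertices with $\epsilon(v)=\sigma_{c(v)}$.

**Lemma 3.1.** *Every $L_\sigma$ is contractible.*

*Proof.* The steps $\pm(1,-1)$ preserve sign, while $\pm(2,0)$ and $\pm(1,1)$ reverse it.

Suppose $\sigma$ is constant. Since $(1,-1)$ has order 24, the complex $\hat L_\sigma$ is a single 24-cycle. Exactly two consecutive vertices are deleted from it, leaving a path.

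Otherwise, let $i$ be the colour for which $\sigma_i$ differs from the other two entries. Translation by $(3,1)$ has order 8 and permutes transitively the eight vertices of any given colour and sign. Hence $\hat L_\sigma$ is a single cyclic chain of eight diamonds
$$\{v,\ v+(1,1),\ v+(2,0),\ v+(3,1)\},\qquad c(v)=i,\quad \epsilon(v)=\sigma_i.$$
Each diamond consists of two triangles sharing the middle edge from $v+(1,1)$ to $v+(2,0)$. Consecutive diamonds share a *joint* of colour $i$. Exactly two vertices are deleted from $\hat L_\sigma$, one of colour 1 and one of colour 2.

If $i=0$, these have equal signs, so they are adjacent and form a middle edge. Deleting them leaves a linear chain of seven diamonds.

If $i\ne0$, they belong to different holes, so they are not adjacent. One is a joint, and deleting it opens the cycle. The other is a middle vertex of a diamond not containing that joint, and deleting it replaces this diamond by a path. The result is again contractible. ∎

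Let $W$ be the group generated by the reflections in the 44 balls $B_v$, $v\in V$. Its polyhedron $P$ contains $(0,0,1)$ in its interior. We write $v$ also for the corresponding reflection.

## 4. A free fibre subgroup

Let $\sigma:W\to\{\pm1\}^3$ be the homomorphism under which $v$ changes the entry $c(v)$, and let $G=\ker\sigma$. Every finite subgroup of $W$ is conjugate into a subgroup generated by a simplex of $L$, and $\sigma$ is injective on these. So $G$ is torsion-free. It also preserves orientation.

Let $X$ be the Davis complex of $W$ [4]. It is a contractible cube complex with vertex set $W$, edges $\{w,wv\}$ labelled by $v\in V$, and all vertex links equal to $L$. Following [8], define a *height* by
$$\phi(1)=0,\qquad \phi(wv)-\phi(w)=\epsilon(v)\,\sigma_{c(v)}(w).$$
The increment changes sign when an edge is reversed. It agrees on opposite sides of a square because adjacent vertices of $L$ have different colours. Hence $\phi$ is well defined and extends affinely over cubes. Its ascending and descending links at $w$ are $L_{\sigma(w)}$ and $L_{-\sigma(w)}$.

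For $g\in G$ we have $\phi(gw)=\phi(g)+\phi(w)$. If $v,v'$ are tangent, then $vv'\in G$ and
$$\phi(w(vv')^m)-\phi(w)=\pm2m\qquad(w\in W).\tag{4.1}$$
Since $\phi(w)$ has the parity of the length of $w$, the restriction $\phi|_G$ is a homomorphism onto $2\mathbb Z$. Define
$$H=\ker(\phi|_G).$$
The $H$-orbits of vertices of $X$ are classified by state and height. All pairs with $(-1)^{\phi}=\sigma_0\sigma_1\sigma_2$ occur.

**Proposition 4.1.** *The group $H$ is uniformly loxodromic.*

*Proof.* Choose $\varepsilon>0$ so that the walls of any two disjoint balls $B_v$ are more than $2\varepsilon$ apart. Suppose $h\in H$ moves $wx$ by less than $\varepsilon$, where $x\in P$ and $w\in W$. By Lemma 2.1, $w^{-1}hw\in G\cap\langle Y\rangle$ for a set $Y\subset V$ of pairwise adjacent or tangent vertices.

If $Y$ has no tangent pair, then $\langle Y\rangle$ is finite and $h=1$.

Otherwise let $v=(k,j)$ and $v'=(k,j+2)$ be a tangent pair in $Y$. No vertex is tangent to both, and colours forbid being tangent to one and adjacent to the other. So $Y\subset\{v,v',(k\pm1,j+1)\}$. The last two vertices are adjacent to each other and to $v,v'$, and they carry the other two colours. Therefore $G\cap\langle Y\rangle=\langle vv'\rangle$, and $hw=w(vv')^m$ for some $m$. Since $\phi(hw)=\phi(w)$, equation (4.1) gives $m=0$. ∎

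Choose $z_1=1$ and $z_2,z_3,z_4\in W$ so that the states and heights of $z_1,\dots,z_4$ are
$$(+++;\,0),\qquad(---;\,-1),\qquad(-++;\,-1),\qquad(+--;\,0).$$
Put
$$\gamma_i=z_i\,(q_1q_2q_3q_4)\,z_i^{-1}\quad(i=1,2),\qquad \gamma_i=z_i\,(p_2'q_2'q_3'p_4'q_4'q_1')\,z_i^{-1}\quad(i=3,4).\tag{4.2}$$

**Proposition 4.2.** *The group $H$ is the fundamental group of a compact orientable surface $\Sigma$ with $\chi(\Sigma)=-42$ and four boundary circles, represented by $\gamma_1,\dots,\gamma_4$. In particular, $H$ is free of rank 43.*

*Proof.* Since $L$ is an orientable surface, $X$ minus its vertices is a 3-manifold with boundary. Orient the cone on $L$ about $w$ with the sign given by the parity of $w$. This defines a $G$-invariant orientation. The boundary consists of the squares labelled by edges of the two octagons.

Thus $\tilde\Sigma=\phi^{-1}(-\frac12)$ is a surface with an $H$-invariant orientation. It is contractible by Lemma 3.1 and the Morse lemma. The group $H$ acts on it freely and cocompactly. Set $\Sigma=H\backslash\tilde\Sigma$.

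*Euler characteristic.* The complex $G\backslash X$ has 176 edges, 244 squares and 76 three-dimensional cubes. A $k$-cube has $k$ slices at half-integer heights. These slices form the two surfaces $H\backslash\phi^{-1}(\pm\frac12)$, each of which is a $K(H,1)$. Hence
$$2\chi(\Sigma)=176-2\cdot244+3\cdot76=-84.$$

*Boundary.* In each square it meets, $\tilde\Sigma$ cuts off a corner. A boundary line therefore crosses edges whose labels run cyclically around one octagon.

At a vertex of height $0$ or $-1$, call a label *active* if its edge crosses height $-\frac12$. The line turns around this vertex as long as the next label is active there. When the next label is inactive, the line continues around the other endpoint of the last edge crossed. Starting at $z_1$ and $z_3$, this rule gives the following two cycles.

| state; height | labels crossed | state; height | labels crossed |
|---|---|---|---|
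| $+++;\ 0$ | $q_4,p_4,q_1$ | $-++;\ -1$ | $q_1',p_1',q_2'$ |
| $++-;\ -1$ | $q_1,p_1,q_2$ | $-+-;\ 0$ | $q_2',p_2'$ |
| $+++;\ 0$ | $q_2,p_2,q_3$ | $++-;\ -1$ | $p_2',q_3'$ |
| $+-+;\ -1$ | $q_3,p_3,q_4$ | $+--;\ 0$ | $q_3',p_3',q_4'$ |
| | | $++-;\ -1$ | $q_4',p_4'$ |
| | | $-+-;\ 0$ | $p_4',q_1'$ |

Both close up modulo $H$ after one turn around the octagon. Reading the last label in each row gives the words $q_1q_2q_3q_4$ and
$$q_2'p_2'q_3'q_4'p_4'q_1'=p_2'q_2'q_3'p_4'q_4'q_1'.$$
The substitution $(\sigma;\phi)\mapsto(-\sigma;-1-\phi)$ preserves active labels. It gives two more cycles with the same words, starting at $z_2$ and $z_4$.

There are exactly two $H$-orbits of $q_1$-edges crossing height $-\frac12$. Their lower endpoints have states $++-$ and $---$. There are likewise two orbits of $q_1'$-edges, with lower states $-++$ and $+-+$. Our four cycles use these four orbits, one each. So they are distinct and exhaust $\partial\Sigma$. ∎

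## 5. Chains of tangent balls

Distances in this section are spherical. Let $\theta\in[0^\circ,90^\circ]$ be the distance from the circle $S^1\times\{0\}$. The centre of $B_{(k,j)}$ lies on the *meridian* $(\cos\theta\,\zeta^k,\sin\theta\,\omega^j)$.

An even ball has centre at $\theta=45^\circ$ and radius $30^\circ$, so it lies in $15^\circ\le\theta\le75^\circ$. An odd ball has centre at $\theta=\arccos\sqrt{2/5}$ and radius $\arccos(2/\sqrt5)=26.56\ldots^\circ$. Its extreme values of $\theta$ are
$$\theta_-=24.20\ldots^\circ,\qquad\theta_+=77.33\ldots^\circ.$$

Define the following balls, called *basic beads*.

- For $-1\le k\le4$, the ball $N_k$ has centre $(\zeta^k,0)$ and radius $15^\circ$. Consecutive $N_k$ are tangent. For even $k$, the ball $N_k$ is tangent to every $B_{(k,j)}$.
- For $i=1,4$, the ball $J_i$ has as a diameter the arc $15^\circ\le\theta\le\theta_-$ on the meridian of $q_i=(k,j)$. It is tangent to $N_k$ and to $B_{q_i}$. Its centre has $\theta=\theta_0=19.60\ldots^\circ$, and its radius is less than $5^\circ$.
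- For $1\le j\le4$, the ball $M_j$ has centre $(0,\omega^j)$. Its radius is $15^\circ$ for even $j$ and $90^\circ-\theta_+$ for odd $j$. It is tangent to every $B_{(k,j)}$.
- For $1\le j\le3$, the ball $M_{j+1/2}$ has as a diameter the short arc of $\{0\}\times S^1$ between $M_j$ and $M_{j+1}$. Its radius is less than $9^\circ$.

**Lemma 5.1.** *Each basic bead has interior disjoint from the other basic beads and from all $B_v$. Each of its points lies on at most one sphere $\partial B_v$. The balls $wA$, for $w\in W$ and $A$ a basic bead, have pairwise disjoint interiors.*

*Proof.* Beads centred on the same coordinate circle have disjoint interiors by construction. The ranges of $\theta$ settle all other pairs except the following three types. For these we bound the inner product of the centres.

- For $J_1$ and $J_4$, it is at most $\frac12$.
- For $J_i$ and an even ball, it is at most
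$$\tfrac1{\sqrt2}(\cos\theta_0\cos30^\circ+\sin\theta_0\cos45^\circ)\le\sqrt{5/8}<\cos35^\circ.$$
- For $M_2$ or $M_4$ and an odd ball, it is less than $\cos45^\circ$.

In each case the distance between the centres exceeds the sum of the radii.

Two balls tangent to a bead at the same point are nested, and no two $B_v$ are nested. This proves the second assertion. The third follows because, for $w\ne1$, the ball $wA$ lies in some $B_v$. ∎

We now follow each word $v_1\cdots v_l$ in (4.2), with indices read cyclically. In the chamber $z_iv_1\cdots v_a\bar P$, for $0\le a<l$, place the translate of the strand from $v_a$ to $v_{a+1}$ in the table below. The states shown are those of the chambers for $i=1,3$. For $i=2,4$ they are negated.

| state | from, to | strand |
|---|---|---|
| $+++$ | $q_4,q_1$ | $J_4,N_1,N_0,N_{-1},J_1$ |
| $++-$ | $q_1,q_2$ | $J_1,N_{-1},N_0,N_1,N_2$ |
| $+++$ | $q_2,q_3$ | $N_2,N_3,N_4$ |
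| $+-+$ | $q_3,q_4$ | $N_4,N_3,N_2,N_1,J_4$ |
| $-++$ | $q_1',p_2'$ | $M_3$ |
| $+++$ | $p_2',q_2'$ | $M_3,M_{7/2},M_4$ |
| $++-$ | $q_2',q_3'$ | $M_4,M_{7/2},M_3,M_{5/2},M_2$ |
| $+--$ | $q_3',p_4'$ | $M_2$ |
| $---$ | $p_4',q_4'$ | $M_2,M_{3/2},M_1$ |
| $-+-$ | $q_4',q_1'$ | $M_1,M_{3/2},M_2,M_{5/2},M_3$ |

A strand that ends in $wA$ at a face of type $v$ is followed by one beginning with $wvA$. These two balls are tangent, since $A$ is tangent to $B_v$. Applying powers of $\gamma_i$ therefore gives a bi-infinite chain $\mathcal C_i$ of successively tangent balls, with 18 balls per period.

Two rows of the table with equal or opposite states share no basic bead. Hence **the 72 balls forming one period of each of $\mathcal C_1,\dots,\mathcal C_4$ lie in distinct $H$-orbits.**

## 6. The cusp and the free group

The balls $B_{p_1}$ and $B_{p_4}$ are tangent, and both are orthogonal to $B_{q_1}$. Put
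$$W_\infty=\langle p_1,p_4\rangle\times\langle q_1\rangle,\qquad u=p_1p_4.$$
Then $G\cap W_\infty=\langle u\rangle$. Thus $u$ normalizes $H$, and $H\cap W_\infty=1$ by (4.1).

**Proposition 6.1.** *There are upper half-space coordinates $(x_1,x_2,x_3,x_4)$, a closed set $T\subset\mathbb R^3\times[0,\infty)$ with complement $U$, and a ball $O\subset\mathbb R^3$, with the following properties.*

(a) *The elements $p_1,p_4$ are reflections in two hyperplanes $x_1=\mathrm{const}$, and $q_1$ is the reflection in $x_2=\frac32$.*

(b) *The set $T$ is $W_\infty$-invariant and lies in $\{1+\eta\le x_2\le2-\eta\}$ for some $\eta>0$. The coordinates $x_3,x_4$ are bounded on $T$.*

(c) *We have $U\subset W_\infty\bar P$, and $hU\subset T$ for $1\ne h\in H$. All $W$-translates of basic beads lie in $T$.*

(d) *The ball $O$ lies in $\{\frac32<x_2\le2\}$ and contains $(0,2,0)$. It is tangent to $N_0$ and meets $T$ only at the point of tangency.*

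*Proof.* The tangency point of $B_{p_1}$ and $B_{p_4}$ is $\xi=(\sqrt{2/3},\sqrt{1/3}\,\omega^{-1})$, since $\nu_{p_1}+\nu_{p_4}=2\sqrt3\,(\xi,1)$. Its spherical distance from $N_0$ is
$$\alpha=\arccos\sqrt{2/3}-15^\circ=20.26\ldots^\circ.$$

We first show that all basic beads, and all $B_v$ with $v\in V\setminus\{p_1,p_4,q_1\}$, are at distance at least $\alpha$ from $\xi$. For the $N$'s and $M$'s this follows from their ranges of $\theta$. The inner product of $\xi$ with the centre of $J_i$ is at most
$$\sqrt{2/3}\cos30^\circ\cos\theta_0+\sqrt{1/3}\sin\theta_0<0.861<\cos30^\circ,$$
so $J_i$ is more than $25^\circ$ from $\xi$.

For the stated vertices $v$ we have $\langle\nu_v,\nu_{p_1}+\nu_{p_4}\rangle\le-2$. Indeed, if $v$ is adjacent to neither $p_1$ nor $p_4$, both products are at most $-1$. If it is adjacent to exactly one, the other product is $-2$ or $-2\sqrt3$ by (3.1). The only common neighbours are $q_1$ and the deleted vertex $(1,-1)$.

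Consequently, the inner product of $\xi$ with the centre of $B_v$ is at most
$$\frac{\sqrt3-1/\sqrt3}{2}<\cos54^\circ\quad\text{(even)},\qquad \frac{2-1/\sqrt3}{\sqrt5}<\cos50^\circ\quad\text{(odd)}.$$
So $B_v$ is more than $23^\circ$ from $\xi$, as required.

Now project stereographically by $y_i=(x\cdot e_i)/(1-x\cdot\xi)$, using the orthonormal basis
$$e_1=(0,i\omega^{-1}),\qquad e_2=(i,0),\qquad e_3=(\sqrt{1/3},-\sqrt{2/3}\,\omega^{-1})$$
of $\xi^\perp$. A ball $\{x\cdot a\ge\beta\}$ with $\xi\cdot a=\beta$ becomes $\{\sum y_i(e_i\cdot a)\ge\beta\}$. Thus $B_{p_1},B_{p_4},B_{q_1}$ become
$$\{y_1\ge\sqrt3\},\qquad\{y_1\le-\sqrt3\},\qquad\{\lambda\le0\},\quad\text{where }\lambda=2+\frac{y_2+y_3}{\sqrt2}.$$
All other $B_v$, $v\in V$, and all basic beads lie in $K=\{|y|\le r_0\}$, where $r_0=\cot(\alpha/2)$. The bead $N_0$ contains $(0,0,r_0)$, which is the image of $\cos\alpha\,\xi+\sin\alpha\,e_3$.

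Let $T=W_\infty\hat K$, and let $O$ have centre $(0,0,2r_0)$ and radius $r_0$.

A point outside $T$ can be moved by $W_\infty$ into $\{|y_1|\le\sqrt3,\ \lambda\ge0\}$. It then lies outside $\hat K$, hence in $\bar P$. This gives $U\subset W_\infty\bar P$.

If $w\notin W_\infty$, the shortest element of $W_\infty w$ begins with a generator other than $p_1,p_4,q_1$. Therefore $w\bar P\subset T$. Together with $H\cap W_\infty=1$, this proves (c).

The centres of $K$ and $O$ both lie in the open Euclidean chamber $\{|y_1|<\sqrt3,\ \lambda>0\}$ of $W_\infty$. So the origin is the unique point of its $W_\infty$-orbit nearest to the centre of $O$. It follows that $O\cap T=\{(0,0,r_0)\}$.

On $O$, the function $\lambda$ is positive with maximum $\lambda_0=2+(\sqrt2+1)r_0$. On $T$ we have $|\lambda|\le2+r_0<\lambda_0$. Change coordinates by a Euclidean similarity so that $x_1$ is proportional to $y_1$, $x_2=\frac32+\lambda/(2\lambda_0)$, and the point of $O$ with $\lambda=\lambda_0$ is $(0,2,0)$. Then (a), (b) and (d) hold. ∎

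Use these coordinates from now on, and define
$$b(x)=x/2,\qquad F=\langle H,b\rangle.$$
Thus $b^+=0$ and $b^-=\infty$. In $\mathbb R^3\times[0,\infty)$, put
$$S=\{1<x_2<2\},\qquad E=\{x_2\le1\}\cup\{x_2\ge2\},\qquad\Pi=\{x_2=1\}.$$
We have the ping-pong inclusions
$$hU\subset T\subset S\quad(1\ne h\in H),\qquad b^kS\subset E\subset U\quad(k\ne0).\tag{6.1}$$

**Proposition 6.2.** *The group $F=H*\langle b\rangle$ is free of rank 44 and uniformly loxodromic.*

*Proof.* By Proposition 6.1(b), the hyperbolic distance $\varepsilon$ between $T\cap\mathbb H^4$ and $E\cap\mathbb H^4$ is positive.

Let $f=b^{k_1}h_1\cdots b^{k_l}h_l$, with $l\ge1$ and all factors nontrivial. By (6.1), $fU\subset E$. In the nested sequence $U\supset fU\supset f^2U\supset\cdots$, each set is therefore at distance at least $\varepsilon$ from the complement of its predecessor. Hence $\operatorname{dist}(T,f^mU)\ge m\varepsilon$ for $m\ge1$. Letting $m\to\infty$ and using the triangle inequality gives $\operatorname{dist}(x,fx)\ge\varepsilon$ for every $x\in\mathbb H^4$.

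Every nontrivial element of the abstract free product is conjugate to such an $f$ or to an element of a factor. Both factors are uniformly loxodromic. ∎

## 7. Closing up the surface

The chain $\mathcal C_1$ contains the segment
$$N_0,\ N_{-1},\ J_1,\ q_1J_1,\ q_1N_{-1},\ q_1N_0.$$
Take the part of $\mathcal C_1$ from $q_1N_0$ to $\gamma_1N_0$, which has $18-4=14$ balls. Add one ball at each end to obtain
$$q_1O,\ q_1N_0,\ \dots,\ \gamma_1N_0,\ \gamma_1O.$$
The balls $O$ and $b^{-1}q_1O$ are tangent at $(0,2,0)$. So applying powers of $\gamma_1b^{-1}$ to these 16 balls gives a new bi-infinite chain $\mathcal C_1'$ of successively tangent balls.

Fix $m\ge1$. Subdivide the segment from $(0,-2,0)$ to $(0,-1,0)$ into $m$ intervals, and take the balls having these intervals as diameters. Their translates by powers of $b$ form a chain $\mathcal C_5$ in $\{x_2<0\}$.

The chains $\mathcal C_1',\mathcal C_2,\mathcal C_3,\mathcal C_4,\mathcal C_5$ are shifted through one period by
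$$\gamma_1b^{-1},\quad\gamma_2,\quad\gamma_3,\quad\gamma_4,\quad b,\tag{7.1}$$
respectively. Let $A_1,\dots,A_\ell$ list one period of each, so that
$$\ell=16+3\cdot18+m=70+m.$$
Call the balls $fA_i$, for $f\in F$, *beads*. A *contact point* is the tangency point of two consecutive beads in an $F$-translate of one of the five chains. One contact point is $a_0=(0,1,0)$, where $bO$ meets $q_1O$.

**Lemma 7.1.**

(a) *The beads $fA_i$, for distinct pairs $(f,i)$, have disjoint interiors. These interiors miss $\Pi$.*

(b) *Every bead lies in $\Omega(F)$.*

(c) *Contact points outside the orbit $Fa_0$ do not lie in $\overline{F\Pi}$. Some neighbourhood of $a_0$ meets $f\Pi$ only for $f=1$.*

*Proof.* (a) Let $\mathcal A$ consist of all $W$-translates of basic beads and all $H$-translates of $O$ and $q_1O$. The interiors of $O$ and $q_1O$ are disjoint subsets of $U$. By Lemma 5.1 and Proposition 6.1, $H$ acts freely on $\mathcal A$, and the members of $\mathcal A$ have pairwise disjoint interiors contained in $S$. By Section 5, the $A_i$ from the first four chains lie in distinct $H$-orbits of $\mathcal A$.

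Every $f\in F\setminus H$ can be written $hf'h'$, where $h,h'\in H$ and the reduced word $f'$ begins and ends with nonzero powers of $b$. By (6.1), $f'S\cap S=\varnothing$. Thus the members of $f\mathcal A$ and $\mathcal A$ have disjoint interiors. Also by (6.1), each member of $F\mathcal A$ has its interior in some slab $b^kS$.

The chain $\mathcal C_5$ lies in $\{x_2<0\}$. This is a $b$-invariant subset of $U$ disjoint from all the slabs. Every $f\notin\langle b\rangle$ maps it into a slab. This proves (a).

(b) and (c). Since $b^k\Pi\subset E$ for every $k$, the inclusions (6.1) give
$$F\Pi\subset HE,\qquad f\Pi\subset\bigcup_kb^kT\quad(f\notin\langle b\rangle).\tag{7.2}$$
Considering the orbit of a point of $\Pi\cap\mathbb H^4$, we obtain
$$\Lambda(F)\subset\overline{F\Pi}\subset\overline{WE},\qquad \Lambda(F)\subset\{\infty\}\cup\{x_2=0\}\cup\bigcup_kb^kT.\tag{7.3}$$

We claim that the $W$-invariant set $\overline{WE}$ misses every basic bead. The set $E$ is $W_\infty$-invariant and lies in $W_\infty\bar P$. So the folding map sends $WE\cap\mathbb H^4$ into $E$. A point $x$ of a basic bead lies in $S$ and on at most one sphere $\partial B_v$. Near $x$, the folding map acts either as the identity or as a reflection fixing $x$. Points of $\mathbb H^4$ near $x$ are therefore folded into $S$, which proves the claim.

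Hence all $W$-translates of basic beads miss $\overline{F\Pi}$, and in particular miss $\Lambda(F)$. The balls $O$ and $q_1O$ meet the last set in (7.3) only at points of $N_0$ and $q_1N_0$, so they also miss $\Lambda(F)$. By (7.2), $\mathcal C_5$ misses $\overline{F\Pi}$. This proves (b).

Every contact point outside $Fa_0$ is $F$-equivalent to a point of $\mathcal C_5$ or of a $W$-translate of a basic bead. It thus lies outside $\overline{F\Pi}$. The assertion about $a_0$ follows from (7.2) and Proposition 6.1(b). ∎

### From tangent balls to orthogonal balls

All beads are Euclidean balls, since $\infty\in\Lambda(F)$. No point lies on three balls with disjoint interiors, so distinct consecutive pairs have distinct contact points.

The action of $F$ on $\Omega(F)$ is free and properly discontinuous, and there are finitely many orbits of beads. By Lemma 7.1, we can therefore choose an $F$-invariant family of pairwise disjoint neighbourhoods of the contact points in $\Omega(F)$ such that:

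- each meets only the two beads through its contact point;
- only the neighbourhood of $a_0$ meets $\Pi$, and it lies in $\{|x_1|<\frac12\}$.

Shrink each $A_i$ slightly about its centre, and extend equivariantly. Call the resulting disjoint balls *large*.

Suppose two Euclidean balls are separated by a gap of width $t$, and one has radius $r$. Their radical plane meets the line of centres inside the gap. That point is the centre of a ball orthogonal to both, of radius at most $\sqrt{t(2r+t)}$. So if the shrinking is slight enough, each chosen neighbourhood contains a *small* ball orthogonal to the two large balls there. Choose one for each orbit of contact points, and extend equivariantly.

Let $\mathcal D$ be the family of all large and small balls. It is a union of bi-infinite chains in which large and small balls alternate. Consecutive balls of a chain are orthogonal, and all other pairs are disjoint. The group $F$ acts freely on $\mathcal D$ with $2\ell$ orbits. All members lie in $\Omega(F)$, and
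$$\text{at most one member of }\mathcal D\text{ meets }\Pi,\text{ and it lies in }\{|x_1|<\tfrac12\}.\tag{7.4}$$

By proper discontinuity, the walls of $\mathcal D$ are locally finite in $\mathbb H^4$. Moreover, **the walls of disjoint members are uniformly separated.** To see this, enlarge an orbit representative $D$ slightly to a ball $D^+\subset\Omega(F)$. Only finitely many members meet $D^+$. The walls of all the others are separated from the wall of $D$ by the wall of $D^+$.

By (7.4), the polyhedron $P'$ outside these half-spaces has nonempty interior. Let $R$ be the right-angled Coxeter group generated by the reflections in $\mathcal D$. Since $F$ preserves $\mathcal D$ and $P'$, we have $\langle R,F\rangle=R\rtimes F$.

Define $\tau:R\rtimes F\to(\mathbb Z/2)^2$ by sending $F$ to $0$, reflections in large balls to $(1,0)$, and reflections in small balls to $(0,1)$. Put
$$\Gamma=\ker\tau.$$
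Then $F\le\Gamma\le\mathrm{Isom}^+(\mathbb H^4)$.

**Proposition 7.2.** *The group $\Gamma$ is a uniformly loxodromic closed orientable surface group of genus $157+m$.*

*Proof.* Let $\Sigma'$ be the boundary connected sum of $\Sigma$ with an annulus, taken along the boundary circle $\gamma_1$. Identify a suitably oriented generator of the annulus group with $b$. Then $\pi_1\Sigma'=F$, $\chi(\Sigma')=-43$, and the five boundary circles are represented by (7.1).

Divide each boundary circle into arcs, one for each large or small ball in a period of the corresponding chain. There are $2\ell$ arcs in all. Their lifts to the universal cover correspond $F$-equivariantly and bijectively to $\mathcal D$. Two lifts are adjacent exactly when the corresponding balls are orthogonal.

Consequently, $R\rtimes F$ is the fundamental group of the orbifold obtained from $\Sigma'$ by making these arcs mirrors that meet at right angles (see [4, Section 11.1]). The cover corresponding to $\tau$ consists of four copies of $\Sigma'$, glued in pairs along arcs and in fours around corners. It is a closed connected surface. Orienting the copies according to their parity in $(\mathbb Z/2)^2$ shows that it is orientable. The glued boundaries form a graph with $4\ell$ edges and $2\ell$ vertices, so
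$$\chi=4(-43)-4\ell+2\ell=-172-2\ell.$$
The genus is $87+\ell=157+m$.

Choose $\varepsilon>0$ smaller than the displacement bound for $F$, and such that the walls of disjoint members of $\mathcal D$ are more than $2\varepsilon$ apart. Suppose $g\in\Gamma$ moves a point $x$ by less than $\varepsilon$. Since $\Gamma$ is normal in $R\rtimes F$, we may assume that $x\in P'$.

Write $g=rf$ with $r\in R$ and $f\in F$. Then $gx\in rP'$. By Lemma 2.1, $r$ lies in a group generated by at most one large and one small reflection, which commute. The map $\tau$ is injective on this group and $\tau(r)=0$, so $r=1$. Thus $g\in F$, and $g=1$ by the choice of $\varepsilon$. ∎

## 8. Proof of Theorem A

Given $g\ge158$, take $m=g-157$, and let $\rho$ be the inclusion of $\Gamma$. Proposition 7.2 gives discreteness and assertion (1).

**Assertion (2).** By (6.1), $\Lambda(H)\subset T\cup\{\infty\}$. Fix $\xi_0\in\Lambda(H)\cap T$. The element $u$ is a nontrivial translation in the $x_1$-direction and normalizes $H$. So every $u^k\xi_0$ lies in $\Lambda(H)$, and hence $\infty\in\Lambda(H)$.

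Fix $1\ne d\in H$. The $H$-orbit of $\rho(d)^+$ is dense in $\Lambda(H)$, so there are $w_n\in H$ with $|w_n\rho(d)^+|\ge4^n$. Put $h_n=b^nw_n$. Then
$$\rho(h_n)\rho(d)^+\longrightarrow\infty=\rho(b)^-.$$
In the boundary of the free group $F=H*\langle b\rangle$, the point $h_nd^+$ is an infinite reduced word beginning with $b^n$. Thus $h_nd^+\to b^+$ in $\partial F$.

The projection $R\rtimes F\to F$ makes $F$ a retract of $\Gamma$. So $F$ is quasi-isometrically embedded, and $h_nd^+\to b^+$ in $\partial\Gamma$ as well.

A Cannon–Thurston map sends the attracting point of each nontrivial element to the attracting point of its image. Applied to $h_ndh_n^{-1}$ and $b$, continuity would give $\rho(h_n)\rho(d)^+\to\rho(b)^+=0$. This is a contradiction.

**Assertion (3).** For each $n$, take the unbounded component of the complement of the $n$-ball in a Cayley graph of $\Gamma$. It is unique because $\Gamma$ is one-ended, and it contains all but finitely many vertices. Map the graph equivariantly to $\mathbb H^4$. The closures of the images of these components are nested compact connected sets with intersection $\Lambda(\Gamma)$. So $\Lambda(\Gamma)$ is connected.

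Now let $o\in P'$. Every point of $\Gamma o$ lies in $Fo$ or in a half-space $\hat D$ with $D\in\mathcal D$. These half-spaces form finitely many $F$-orbits of compact subsets of $\mathbb H^4\cup\Omega(F)$. Distinct ones therefore accumulate only on $\Lambda(F)$. Hence
$$\Lambda(\Gamma)\subset\Lambda(F)\cup\bigcup_{D\in\mathcal D}D.$$
By (7.3) and (7.4), $\Lambda(\Gamma)\cap\Pi\subset\{|x_1|<\frac12\}$. Applying powers of $b$, we find that the relatively open subset
$$Z=\Lambda(\Gamma)\cap\{x\in\mathbb R^3:x_1>\tfrac12\}$$
misses every plane $\{x_2=2^{-n}\}$ with $n\ge0$.

Choose integers $k_n$ such that the first coordinate of $u^{k_n}\xi_0$ differs from $2^n$ by a bounded amount. The points $\xi_n=b^nu^{k_n}\xi_0$, for $n\ge1$, lie in $\Lambda(\Gamma)$ and converge to $(1,0,0)$. In particular $(1,0,0)\in Z$.

The second coordinate of $\xi_n$ exceeds $2^{-n}$. Therefore no connected subset of $Z$ contains both $\xi_n$ and $(1,0,0)$. So $Z$ contains no connected neighbourhood of $(1,0,0)$, and $\Lambda(\Gamma)$ is not locally connected. Every continuous image of the circle in $S^3$ is locally connected, so (3) follows.

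**Free groups.** One copy of $\Sigma'$ is a $\pi_1$-injective subsurface of the closed surface, with fundamental group $F$. Attach bands along essential arcs of its complement, one at a time. This gives free subgroups $F\le F'\le\Gamma$ of every rank from 44 to $2g-1$. Each is uniformly loxodromic and retracts onto $F$, so the proof of (2) applies to it. Since $g$ can be arbitrarily large, every rank $r\ge44$ occurs. ∎

## References

1. O. Baker and T. Riley, *Cannon–Thurston maps do not always exist*, Forum Math. Sigma 1 (2013), e3.
2. M. Bestvina and N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997), 445–470.
3. J. Cannon and W. Thurston, *Group invariant Peano curves*, Geom. Topol. 11 (2007), 1315–1355.
4. M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton University Press, 2008.
5. S. Douba, G.-S. Lee, L. Marquis and L. Ruffoni, *Convex cocompact groups in real hyperbolic spaces with limit set a Pontryagin sphere*, arXiv:2502.09470.
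6. B. Dular, *A surface-group action on real-hyperbolic space with no Cannon–Thurston map*, arXiv:2611.03855.
7. M. Gromov, H. B. Lawson and W. Thurston, *Hyperbolic 4-manifolds and conformally flat 3-manifolds*, Publ. Math. IHÉS 68 (1988), 27–45.
8. K. Jankiewicz, S. Norin and D. Wise, *Virtually fibering right-angled Coxeter groups*, arXiv:1711.11505.
9. M. Mj, *Cannon–Thurston maps for surface groups*, Ann. of Math. 179 (2014), 1–80.
10. M. Mj, *Cannon–Thurston maps for Kleinian groups*, Forum Math. Pi 5 (2017), e1.
11. M. Mj, *Cannon–Thurston maps*, Proceedings of the ICM 2018, 885–917; arXiv:1712.00760.
12. E. Vinberg and O. Shvartsman, *Discrete groups of motions of spaces of constant curvature*, in Geometry II, Encyclopaedia Math. Sci. 29, Springer, 1993.
13. *A real hyperbolic convex cocompact group with a free subgroup without Cannon–Thurston map and another free subgroup with proper conjugation*, arXiv:2612.12693.
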